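# Entropic smoothing and smooth partitions of unity on nonseparable Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a 1966 theorem of Bonic and Frampton, a separable Banach space with a $C^k$ bump function admits $C^k$ partitions of unity. It has been an open problem whether separability is needed. We solve this problem for $k=\infty$: every Banach space with a $C^\infty$ bump admits $C^\infty$ partitions of unity, so every continuous map on it can be approximated by $C^\infty$ maps. For finite $k$, we show that a $C^{k+1}$ bump yields $C^k$ partitions of unity, and we reduce the problem for $C^k$ bumps to the approximation of a single map. The partitions are written in terms of the entropic regularization of a lower-level problem whose solution map is the identity. No fixed reference measure is adequate for this in a nonseparable space. We use the derivative of the bump to construct one that depends smoothly on the parameter, and a Danskin-type lemma shows that it puts mass arbitrarily close to the minimizer.

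## 1 Introduction

Consider the approximation problem

$$\text{find } \tilde f\in C^k(U,W)\ \text{ such that }\ \|\tilde f(x)-f(x)\|<\varepsilon(x)\quad\forall x\in U, \tag{AP}$$

where $U$ is an open subset of a real Banach space $X$, $W$ is a normed space, and $f:U\to W$ and $\varepsilon:U\to(0,\infty)$ are continuous. If (AP) is always solvable, then $X$ carries a $C^k$ *bump*, that is, a nonzero $C^k$ function with bounded support. The usual route in the opposite direction goes through partitions of unity, which are also the basic gluing tool on Banach manifolds. Bonic and Frampton [3] proved that a bump suffices to construct them when $X$ is separable. Their theorem leaves the following question:

> **(Q)** Does every Banach space with a $C^k$ bump admit $C^k$ partitions of unity?

This is one of the central problems on smoothness in nonseparable spaces. We refer to [4, Chapter VIII], [11, Chapter 7] and [14, Section 16] for its history.

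Existing answers require additional structure. Toruńczyk [20] characterized the existence of smooth partitions of unity by embeddings into $c_0(\Gamma)$ with smooth coordinates, and settled the case of Hilbert spaces. Question (Q) has a positive answer if $X$ is weakly compactly generated [9], if $X^*$ is weakly compactly generated [17], or if $X=C(K)$ [10]. Other results assume a locally uniformly rotund norm together with further hypotheses [8, 21]. Haydon [12] and Johanis [13] gave general criteria that recover most known cases. To the best of our knowledge, (Q) has remained open for every $k$, including $k=\infty$. The real-analytic version of (AP), where partitions of unity are unavailable, is studied in [2, 22].

One step of our proof is phrased in terms of smoothing methods in bilevel optimization. A value function $v(x)=\min_{y\in Y}g(x,y)$ can be smoothed by the *entropic regularization* $-\mu\ln\int_Y\exp(-g(x,y)/\mu)\,dy$; see [7, 16]. Alcantara and Takeda [1] extended this scheme to nonsmooth $g$ and unbounded $Y\subseteq\mathbb R^m$. They first smooth $g$, and then integrate over compact sets $Y_\mu\nearrow Y$ of controlled volume. They show that the normalized weights concentrate on the solution set, and they identify the limiting gradients by Danskin-type theorems. In Section 4.2 we use weights of this form for the lower-level problem

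$$v(x):=\min_{y\in X}\rho(x-y), \tag{LL}$$

where $\rho$ is comparable to the norm and smooth away from the origin. Its value is $0$ and its solution is $y=x$, so the objects of interest are the weights. Once they are smooth, locally finite and concentrated near the solution, a truncation turns them into the required partitions of unity.

The obstacle is the reference measure. A nonseparable space contains uncountably many disjoint balls, so no fixed $\sigma$-finite measure charges every open set. The measure must therefore depend on $x$. It must also do so smoothly, although the smooth selection of points near $x$ is essentially what (Q) asks for.

#### Contributions of this work

We prove that **every Banach space with a $C^\infty$ bump admits $C^\infty$ partitions of unity** (Theorem 4.8). This answers (Q) for $k=\infty$, with no assumption on the density or the linear structure of the space. The same conclusion holds for paracompact manifolds modelled on such a space.

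For finite $k$ our answer is not complete, because one derivative is lost: we obtain $C^k$ partitions of unity from a $C^{k+1}$ bump. We also show that a space with a $C^k$ bump admits $C^k$ partitions of unity if and only if one map, the derivative of $\rho$, lies within distance $1/4$ of a $C^k$ map (Theorem 4.7).

The new ingredient is the reference measure. The dual $X^*$ has linear coordinates in $c_0(\Gamma)$ even when $X$ does not. We read these coordinates off the gradient $D\rho(x-y)$ at a trial point $y$, use the large ones to propose new trial points, and repeat. A Danskin-type lemma shows that the trial points accumulate at $x$.

The coordinates on $X^*$ are due to Tacon [19] and Fabian and Godefroy [6]. Attaching separable subspaces to finite sets of large coordinates goes back to [9, 12]. The duality map has been used to transfer structure from $X^*$ to $X$ in renorming theory [18].

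#### Organization of the paper

Section 2 collects definitions and two classical tools. Section 3 studies regularized lower-level problems on subspaces and constructs the coordinates on $X^*$. Section 4 builds the reference measures, analyzes the entropic regularization of (LL), and proves the main theorems. Section 5 lists what remains open.

## 2 Mathematical Preliminaries

All spaces are real and all derivatives are Fréchet derivatives. We take $k\in\{1,2,\dots,\infty\}$, with $\infty+1=\infty$. The open ball with center $x$ and radius $\delta$ is $B_\delta(x)$, and $\operatorname{cl}$ denotes norm closure. We write $\operatorname{dens}Z$ for the least *infinite* cardinal $\kappa$ such that $Z$ has a dense subset of cardinality at most $\kappa$. The space $c_0(\Gamma)$ carries the supremum norm. We fix a $C^\infty$ function $\sigma:\mathbb R\to[0,1]$ with

$$\sigma=0\ \text{ on }(-\infty,\tfrac12],\qquad \sigma=1\ \text{ on }[1,\infty).$$

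### 2.1 Variational analysis

We use Ekeland's principle [5] in the following form.

**Theorem 2.1.** *Let $Y$ be a Banach space, and let $\varphi:Y\to\mathbb R$ be differentiable and bounded below. For every $\mu>0$ there is $y\in Y$ with $\varphi(y)\le\inf\varphi+\mu$ and $\|D\varphi(y)\|\le\mu$.*

A subspace $Y\subseteq X$ *norms* a set $Z\subseteq X^*$ if $\|\xi|_Y\|=\|\xi\|$ for all $\xi\in Z$. Both sides are continuous in $\xi$, so $Y$ then norms $\operatorname{cl}Z$. Every $Z$ is normed by the span of a set of cardinality at most $\operatorname{dens}Z$. Indeed, for each $\xi$ in a dense subset of $Z$, choose a sequence in the unit ball along which $\xi$ tends to $\|\xi\|$.

### 2.2 Partitions of unity and gauges

**Definition 2.2.** A family of functions on an open set $U$ is *locally finite* if every point has a neighborhood on which all but finitely many members vanish. We say that $U$ *admits $C^k$ partitions of unity* if the following holds for every open cover $\mathcal U$ of $U$: there is a locally finite family of nonnegative $C^k$ functions on $U$, with sum $1$, each having its support in a member of $\mathcal U$.

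**Definition 2.3.** A *$C^k$ gauge* on $X$ is a positively homogeneous function $\rho$, of class $C^k$ on $X\setminus\{0\}$, such that for some $b\ge1$,

$$\|u\|\le\rho(u)\le b\|u\|\qquad\forall u\in X. \tag{2.1}$$

We write $J(u):=D\rho(u)\in X^*$ for $u\ne0$.

A gauge need not be convex. The map $J$ is norm continuous, and Euler's identity $J(u)(u)=\rho(u)$ gives

$$\|J(u)\|\ge1\qquad\forall u\ne0. \tag{2.2}$$

The next construction is due to Leduc [15].

**Lemma 2.4.** *If $X$ has a $C^k$ bump, then it has a $C^k$ gauge.*

*Proof.* After a translation and rescalings, the bump equals $2$ at the origin and vanishes outside $B_1(0)$. Composing it with $\sigma$ gives a $C^k$ function $\beta:X\to[0,1]$ that vanishes outside $B_1(0)$ and equals $1$ on $B_{1/b}(0)$ for some $b\ge1$. For $u\ne0$, put

$$I(u):=\int_0^\infty\beta(tu)\,dt\in\Big[\frac1{b\|u\|},\frac1{\|u\|}\Big].$$

Near $u_0\neq0$ the integral may be taken over the compact interval $[0,2/\|u_0\|]$. Differentiation under the integral sign shows that $I$ is $C^k$ there. Since $I(tu)=I(u)/t$ for $t>0$, the function $\rho:=1/I$, with $\rho(0):=0$, is a $C^k$ gauge. ∎

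## 3 Quadratic Regularization

In this section $\rho$ is a $C^1$ gauge on $X$. For a closed subspace $Y$, we put

$$\Lambda(Y):=\overline{\operatorname{span}}\{J(y):y\in Y\setminus\{0\}\}\subseteq X^*.$$

### 3.1 Danskin-type lemmas

We begin with a classical density statement, obtained by adding a quadratic term to a linear objective.

**Lemma 3.1.** *For every closed subspace $Y$, the set $\{\xi|_Y:\xi\in\Lambda(Y)\}$ is dense in $Y^*$.*

*Proof.* Let $\zeta\in Y^*$ and $\varphi(y):=\frac12\rho(y)^2-\zeta(y)$ for $y\in Y$. By (2.1), $\varphi$ is bounded below and $D\varphi(0)=-\zeta$. For $y\ne0$ we have $D\varphi(y)=\rho(y)J(y)|_Y-\zeta$. Theorem 2.1 shows that $\|D\varphi\|$ takes arbitrarily small values, which proves the claim. ∎

Next, consider the restriction of (LL) to $Y$, with value function

$$v_Y(x):=\inf_{y\in Y}\rho(x-y).$$

This function is constant along $Y$. Danskin's formula therefore suggests that the gradient $J(x-y)$ at a minimizer annihilates $Y$. Minimizers need not exist, but an approximate version suffices, and it gives a test for membership in $Y$.

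**Lemma 3.2.** *Let $Y$ be a closed subspace and $x\in X$.*

*(a) If $x\notin Y$, then for every $\mu>0$ there is $y_\mu\in Y$ with $\rho(x-y_\mu)\le v_Y(x)+\mu$ and $\|J(x-y_\mu)|_Y\|\le\mu$.*

*(b) Let $G:X\setminus\{0\}\to X^*$ be continuous with $\|G-J\|\le1/4$ everywhere, and let $D$ be dense in $Y$. If $Y$ norms $\{G(x-y):y\in D\setminus\{x\}\}$, then $x\in Y$.*

*Proof.* If $x\notin Y$, then $y\mapsto\rho(x-y)$ is nonnegative and differentiable on $Y$, with derivative $-J(x-y)|_Y$. Thus (a) follows from Theorem 2.1.

For (b), suppose that $x\notin Y$. By continuity, $\|G(x-y)|_Y\|=\|G(x-y)\|$ for all $y\in Y$. Using (2.2), we obtain

$$\|J(x-y)|_Y\|\ge\|G(x-y)\|-\tfrac14\ge\|J(x-y)\|-\tfrac12\ge\tfrac12\qquad\forall y\in Y.$$

This contradicts (a). ∎

### 3.2 Coordinates on the dual space

The following proposition is known from the projectional resolutions of [19, 6]. Its proof is short in our setting, so we include it.

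**Proposition 3.3.** *Let $X$ have a $C^1$ gauge. Then there are a set $\Gamma$, a linear operator $T:X^*\to c_0(\Gamma)$ with $\|T\|\le1$, and separable subspaces $Z_\gamma\subseteq X^*$, $\gamma\in\Gamma$, such that*

$$\xi\in\overline{\operatorname{span}}\bigcup\{Z_\gamma:(T\xi)_\gamma\ne0\}\qquad\forall\xi\in X^*. \tag{3.1}$$

*Proof.* The continuity of $J$ has two consequences.

1. For every closed subspace $Y$, $\operatorname{dens}\Lambda(Y)\le\operatorname{dens}Y$.
2. If $Y$ is the closure of the union of a chain $(Y_i)$ of closed subspaces, then $\Lambda(Y)=\operatorname{cl}\bigcup_i\Lambda(Y_i)$.

We use induction on $\kappa:=\operatorname{dens}X$. If $\kappa=\aleph_0$, then $X^*=\Lambda(X)$ by Lemma 3.1, so $X^*$ is separable. Take a sequence $(x_j)$ dense in the unit ball, and put $T\xi:=(\xi(x_j)/j)_{j\ge1}$ and $Z_j:=X^*$. Since $T$ is injective, (3.1) holds.

Now let $\kappa>\aleph_0$. Call a closed subspace $Y$ *admissible* if it norms $\Lambda(Y)$. By property 2, the closure of the union of a chain of admissible subspaces is admissible. Moreover, every closed subspace $Y$ lies in an admissible one of the same density. To see this, use property 1 to choose closed subspaces $Y=Y^0\subseteq Y^1\subseteq\cdots$ of that density such that $Y^{j+1}$ norms $\Lambda(Y^j)$. By property 2, the closure of their union is admissible.

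Let $\{x_\tau:\tau<\kappa\}$ be dense in $X$. Transfinite recursion gives increasing admissible subspaces $(Y_\tau)_{\tau\le\kappa}$ with

$$Y_0=\{0\},\qquad x_\tau\in Y_{\tau+1},\qquad \operatorname{dens}Y_\tau\le\max\{\aleph_0,|\tau|\},$$

and with $Y_\lambda=\operatorname{cl}\bigcup_{\tau<\lambda}Y_\tau$ at limit ordinals $\lambda$. In particular, $Y_\kappa=X$.

The restriction map $\Lambda(Y_\tau)\to Y_\tau^*$ is isometric by admissibility and has dense range by Lemma 3.1. Hence it is onto. Let $E_\tau$ be its inverse, and put $P_\tau\xi:=E_\tau(\xi|_{Y_\tau})$. Then $\|P_\tau\|\le1$, $P_\tau$ is the identity on $\Lambda(Y_\tau)$, $P_0=0$, and $P_\kappa$ is the identity on $X^*$. For $\tau\le\lambda$ we also have $P_\tau P_\lambda=P_\tau$, because $P_\lambda\xi$ and $\xi$ agree on $Y_\lambda$.

We claim that for every $\xi\in X^*$ and every limit ordinal $\lambda\le\kappa$,

$$P_\tau\xi\to P_\lambda\xi\quad\text{as }\tau\nearrow\lambda. \tag{3.2}$$

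Given $\epsilon>0$, property 2 yields $\tau_0<\lambda$ and $\zeta\in\Lambda(Y_{\tau_0})$ with $\|P_\lambda\xi-\zeta\|<\epsilon$. For $\tau_0\le\tau<\lambda$, we get $\|P_\tau\xi-\zeta\|=\|P_\tau(P_\lambda\xi-\zeta)\|<\epsilon$. This proves (3.2).

For $\tau<\kappa$, put $\xi_\tau:=(P_{\tau+1}-P_\tau)\xi\in\Lambda(Y_{\tau+1})$. By (3.2) and transfinite induction,

$$\xi\in\overline{\operatorname{span}}\{\xi_\tau:\tau<\kappa\}. \tag{3.3}$$

For each $\epsilon>0$, only finitely many $\tau$ satisfy $\|\xi_\tau\|>\epsilon$. Otherwise there would be a strictly increasing sequence of such ordinals, and (3.2) would fail at its supremum.

Each $Y_{\tau+1}$ has density less than $\kappa$ and carries the gauge $\rho|_{Y_{\tau+1}}$. The induction hypothesis gives a set $\Gamma_\tau$, an operator $T_\tau$ and subspaces $Z^\tau_\gamma\subseteq Y_{\tau+1}^*$. On $\Gamma:=\{(\tau,\gamma):\tau<\kappa,\ \gamma\in\Gamma_\tau\}$, define

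$$(T\xi)_{(\tau,\gamma)}:=\tfrac12\big(T_\tau(\xi_\tau|_{Y_{\tau+1}})\big)_\gamma,\qquad Z_{(\tau,\gamma)}:=E_{\tau+1}(Z^\tau_\gamma).$$

Since $\|\xi_\tau\|\le2\|\xi\|$, we have $\|T\|\le1$, and the preceding paragraph shows that $T\xi\in c_0(\Gamma)$. Finally, $\xi_\tau=E_{\tau+1}(\xi_\tau|_{Y_{\tau+1}})$. By the induction hypothesis, every $\xi_\tau$ lies in the right-hand side of (3.1), and (3.3) completes the proof. ∎

## 4 Entropic Regularization

We work under the following assumption until the end of Section 4.2.

**Assumption 4.1.** $X$ has a $C^k$ gauge $\rho$, and there is a $C^k$ map $G:X\setminus\{0\}\to X^*$ with $\|G(u)-J(u)\|\le1/4$ for all $u\ne0$.

If $\rho$ is a $C^{k+1}$ gauge, the assumption holds with $G=J$. We fix $\Gamma$, $T$ and $(Z_\gamma)$ as in Proposition 3.3.

### 4.1 Reference measures

For a finite set $F\subseteq\Gamma$, let $Z_F$ be the span of $\bigcup_{\gamma\in F}Z_\gamma$. It is separable, so we can choose a countable set $N_F\subseteq X$ whose span norms $Z_F$. Let $D_F$ be the linear span over $\mathbb Q$ of $\bigcup_{F'\subseteq F}N_{F'}$. Then $D_F$ is countable, contains $0$, and increases with $F$. Fix an enumeration of each $D_F$, with repetitions allowed, and let $D_F^n$ be the set of its first $n$ terms.

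**Definition 4.2.** A *path* of length $m\ge0$ is a sequence

$$c=(y_0,\gamma_1,y_1,\dots,\gamma_m,y_m)$$

with $\gamma_i\in\Gamma$ and $y_i\in D_{F_i}$, where $F_i:=\{\gamma_1,\dots,\gamma_i\}$ and $F_0:=\emptyset$. Its *endpoint* is $e(c):=y_m$, and its *index set* is $F(c):=F_m$. The path is *active at* $x$ if

$$y_{i-1}\ne x\quad\text{and}\quad\big(TG(x-y_{i-1})\big)_{\gamma_i}\ne0\qquad\text{for }i=1,\dots,m.$$

The next lemma is the key step.

**Lemma 4.3.** *Every $x\in X$ lies in the closure of the set $D(x)$ of endpoints of paths active at $x$.*

*Proof.* Let $\mathcal F$ be the family of index sets of paths active at $x$. It contains $\emptyset$. Activity places no condition on the endpoint, so

$$D(x)=\bigcup_{F\in\mathcal F}D_F.$$

The family $\mathcal F$ is closed under finite unions. Indeed, let $c$ and $c'$ be active at $x$. Delete the endpoint of $c$ and append the whole sequence $c'$. The result is a path because $D_F$ increases with $F$. It is active at $x$, and its index set is $F(c)\cup F(c')$.

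It follows that $D(x)$ is a linear space over $\mathbb Q$. Hence

$$Y:=\operatorname{cl}D(x)\qquad\text{and}\qquad Z:=\operatorname{cl}\bigcup_{F\in\mathcal F}Z_F$$

are closed subspaces of $X$ and $X^*$. Since $Y$ contains $N_F$ for every $F\in\mathcal F$, it norms $Z$.

Let $y\in D(x)\setminus\{x\}$, and let $c$ be a path active at $x$ with endpoint $y$. If $(TG(x-y))_\gamma\ne0$, then the extended path $(c,\gamma,0)$ is also active at $x$, so $Z_\gamma\subseteq Z$. By (3.1), $G(x-y)\in Z$. Thus $Y$ norms all these functionals, and Lemma 3.2(b) gives $x\in Y$. ∎

We now replace activity by smooth weights. For $n\ge1$, put $G_n(u):=\sigma(n\rho(u))G(u)$ and $G_n(0):=0$. This map vanishes near the origin, so it is $C^k$ on $X$. Let $\mathcal C_n$ be the set of paths of length at most $n$ with $y_i\in D^n_{F_i}$ for all $i$. For $c\in\mathcal C_n$ of length $m$, define the $C^k$ function

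$$\omega_{n,c}(x):=\prod_{i=1}^m\sigma\Big(n\,\big(TG_n(x-y_{i-1})\big)_{\gamma_i}^2\Big), \tag{4.1}$$

where an empty product equals $1$. If $c$ is active at $x$, then $c\in\mathcal C_n$ and $\omega_{n,c}(x)=1$ for all large $n$.

**Lemma 4.4.** *For each $n$, the family $(\omega_{n,c})_{c\in\mathcal C_n}$ is locally finite on $X$.*

*Proof.* Fix $\bar x\in X$. Lengths are bounded by $n$, so it suffices to treat each length, which we do by induction. There are at most $n$ paths of length $0$ in $\mathcal C_n$.

Suppose that on a neighborhood $V$ of $\bar x$, the weights of all paths of length $m$ vanish, except possibly those of $c_1,\dots,c_r$. A path of length $m+1$ in $\mathcal C_n$ has the form $(c,\gamma,y)$ with $c\in\mathcal C_n$. Its weight is

$$\omega_{n,c}(x)\,\sigma\Big(n\,\big(TG_n(x-e(c))\big)_\gamma^2\Big).$$

This vanishes on $V$ unless $c=c_j$ for some $j$.

Put $\delta:=(2n)^{-1/2}$. Let $A_j$ be the finite set of coordinates at which $TG_n(\bar x-e(c_j))\in c_0(\Gamma)$ has modulus greater than $\delta/2$. The map $x\mapsto TG_n(x-e(c_j))$ is continuous in the supremum norm. After shrinking $V$, its coordinates outside $A_j$ have modulus at most $\delta$ throughout $V$, for each $j$. Hence the weight of $(c_j,\gamma,y)$ vanishes on $V$ unless $\gamma\in A_j$. For each such $\gamma$ there are at most $n$ choices of $y$. ∎

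By Lemma 4.4, $M_n:=\sum_{c\in\mathcal C_n}\omega_{n,c}$ is a $C^k$ function. The paths of length $0$ give $M_n\ge1$. For $N\ge1$ and $x,y\in X$, define

$$p_N(x,y):=\sum_{n=1}^N\frac{2^{-n}}{M_n(x)}\sum_{c\in\mathcal C_n,\ e(c)=y}\omega_{n,c}(x). \tag{4.2}$$

The finitely supported measures $p_N(x,\cdot)$ take the place of Lebesgue measure on the sets $Y_\mu$ in [1].

**Proposition 4.5.** *The functions (4.2) have the following properties.*

*(a) For each $N$, $(p_N(\cdot,y))_{y\in X}$ is a locally finite family of nonnegative $C^k$ functions.*

*(b) For all $x$ and $N$, $\frac12\le\sum_y p_N(x,y)\le1$.*

*(c) $p_N(x,y)$ is nondecreasing in $N$.*

*(d) For every $\bar x\in X$ and $\epsilon>0$, there are $\bar y\in B_\epsilon(\bar x)$ and $N$ with $p_N(\bar x,\bar y)>0$.*

*Proof.* Part (a) follows from Lemma 4.4. Parts (b) and (c) are immediate from (4.2). For (d), Lemma 4.3 gives a path $c$ active at $\bar x$ with $\bar y:=e(c)\in B_\epsilon(\bar x)$. For large $N$ we have $c\in\mathcal C_N$ and $\omega_{N,c}(\bar x)=1$. ∎

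### 4.2 Smooth approximation of the value function

Following [1], we first smooth the lower-level objective. For $\mu>0$, put $\rho_\mu(u):=\sigma(\rho(u)/\mu)\rho(u)$. This function is $C^k$ on $X$, and

$$\max\{0,\rho-\mu\}\le\rho_\mu\le\rho. \tag{4.3}$$

With $N(\mu):=\lceil1/\mu\rceil$, the entropic regularization of (LL) and its weights are

$$v_\mu(x):=-\mu\ln\sum_{y\in X}p_{N(\mu)}(x,y)\exp\big(-\mu^{-1}\rho_\mu(x-y)\big),$$

$$\alpha_\mu(x,y):=p_{N(\mu)}(x,y)\exp\Big(\mu^{-1}\big(v_\mu(x)-\rho_\mu(x-y)\big)\Big).$$

By Proposition 4.5(a) and (b), $v_\mu$ is of class $C^k$. Moreover, $(\alpha_\mu(\cdot,y))_{y\in X}$ is a locally finite family of nonnegative $C^k$ functions with sum $1$. As in [1], convergence of the values forces the weights to concentrate.

**Theorem 4.6.** *Suppose that Assumption 4.1 holds, and let $\bar x\in X$ and $\epsilon>0$. As $(x,\mu)\to(\bar x,0)$,*

$$v_\mu(x)\to0=v(\bar x)\qquad\text{and}\qquad\sum_{y\in B_\epsilon(\bar x)}\alpha_\mu(x,y)\to1.$$

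*Proof.* Proposition 4.5(b) and (4.3) give $v_\mu\ge0$. Let $\eta>0$. By Proposition 4.5(d) and (2.1), there are $\bar y$ and $N$ with $\rho(\bar x-\bar y)<\eta$ and $p_N(\bar x,\bar y)>0$. By continuity and Proposition 4.5(c), there is $a>0$ such that

$$p_{N(\mu)}(x,\bar y)\ge a\qquad\text{and}\qquad\rho(x-\bar y)<\eta$$

whenever $x$ is close to $\bar x$ and $\mu$ is small. Keeping only the term $y=\bar y$ gives $v_\mu(x)\le\eta-\mu\ln a$. Since $\eta$ is arbitrary, the first limit follows.

We may now assume that $\|x-\bar x\|\le\epsilon/2$ and $v_\mu(x)\le\epsilon/4$. If $y\notin B_\epsilon(\bar x)$, then $\rho_\mu(x-y)\ge\epsilon/2-\mu$ by (2.1) and (4.3). Proposition 4.5(b) therefore gives

$$\sum_{y\notin B_\epsilon(\bar x)}\alpha_\mu(x,y)\le\exp\Big(1-\frac{\epsilon}{4\mu}\Big)\to0.\qquad∎$$

### 4.3 Partitions of unity

We first give a criterion valid for every $k$.

**Theorem 4.7.** *Let $X$ be a Banach space with a $C^k$ bump, and let $\rho$ be any $C^k$ gauge on $X$. The following are equivalent.*

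*(a) There is a $C^k$ map $G:X\setminus\{0\}\to X^*$ with $\|G-D\rho\|\le1/4$ everywhere.*

*(b) Every open subset of $X$ admits $C^k$ partitions of unity.*

*(c) Problem (AP) is solvable for all $U$, $W$, $f$ and $\varepsilon$.*

*Proof.* (a)⇒(b). Assumption 4.1 holds, so the weights $\alpha_\mu$ are available. Let $\mathcal U$ be a cover of an open set $U$ by open subsets. For $y\in U$, put

$$r(y):=\tfrac12\sup\{t\in(0,1]:B_t(y)\text{ lies in a member of }\mathcal U\}>0.$$

The closed ball with center $y$ and radius $r(y)$ lies in a member of $\mathcal U$. By the triangle inequality,

$$\bar x\in U,\ \ \|y-\bar x\|\le r(\bar x)\quad\Longrightarrow\quad y\in U\ \text{ and }\ r(y)\ge r(\bar x)/2. \tag{4.4}$$

For $n\ge1$ and $y\in U$, define

$$\phi_{n,y}(x):=\alpha_{1/n}(x,y)\Big[1-\sigma\Big(\frac{\rho(x-y)}{r(y)}\Big)\Big],\qquad S_n:=\sum_{y\in U}\phi_{n,y}.$$

The bracket equals $1$ near $x=y$, so $\phi_{n,y}$ is $C^k$. It vanishes outside $B_{r(y)}(y)$ by (2.1). For each $n$ the family $(\phi_{n,y})_{y\in U}$ is locally finite, so $S_n$ is $C^k$ as well.

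Fix $\bar x\in U$ and put $\epsilon:=r(\bar x)/(8b)$. If $x,y\in B_\epsilon(\bar x)$, then (2.1) and (4.4) give

$$\rho(x-y)\le2b\epsilon=r(\bar x)/4\le r(y)/2.$$

Thus the bracket equals $1$, and

$$S_n(x)\ge\sum_{y\in B_\epsilon(\bar x)}\alpha_{1/n}(x,y)\qquad\forall x\in B_\epsilon(\bar x).$$

By Theorem 4.6, there are an integer $\bar n$ and a neighborhood $V\subseteq U$ of $\bar x$ such that $S_{\bar n}\ge1/2$ on $V$.

Put $s_n:=\sigma(2S_n)$. This function vanishes where $S_n\le1/4$, so the quotient $s_n/S_n$, extended by zero, is $C^k$. Define on $U$

$$\psi_{n,y}:=\phi_{n,y}\,\frac{s_n}{S_n}\prod_{j<n}(1-s_j).$$

These functions are nonnegative and $C^k$, and each has its support in a member of $\mathcal U$. On $V$ we have $s_{\bar n}=1$, so $\psi_{n,y}=0$ there for all $n>\bar n$. Hence the whole family is locally finite on $U$. Finally, on $V$,

$$\sum_{n,y}\psi_{n,y}=\sum_{n\le\bar n}s_n\prod_{j<n}(1-s_j)=1-\prod_{j\le\bar n}(1-s_j)=1.$$

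(b)⇒(c). The open sets $O_z:=\{x\in U:\|f(x)-f(z)\|<\varepsilon(x)\}$, $z\in U$, cover $U$. Take a $C^k$ partition of unity $(\psi_i)$ with $\psi_i$ supported in $O_{z_i}$. Then $\tilde f:=\sum_i\psi_if(z_i)$ solves (AP).

(c)⇒(a). Apply (c) with $U=X\setminus\{0\}$, $W=X^*$, $f=D\rho$ and $\varepsilon=1/4$. ∎

Our main result follows at once.

**Theorem 4.8.** *Let $X$ be a real Banach space of arbitrary density. If $X$ has a $C^{k+1}$ bump, then every open subset of $X$ admits $C^k$ partitions of unity, and (AP) is always solvable. In particular, the following are equivalent.*

*(a) $X$ has a $C^\infty$ bump.*

*(b) Every open subset of $X$ admits $C^\infty$ partitions of unity.*

*(c) Problem (AP) with $k=\infty$ is solvable for all $U$, $W$, $f$ and $\varepsilon$.*

*Proof.* Lemma 2.4 gives a $C^{k+1}$ gauge $\rho$. Condition (a) of Theorem 4.7 holds with $G=D\rho$, which proves the first assertion.

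For $k=\infty$ this gives (a)⇒(b), and (b)⇒(c) was shown in the preceding proof. If (c) holds, choose $\tilde f\in C^\infty(X)$ with $|\tilde f(x)-\|x\||<1/4$ for all $x$. Then $1-\sigma\circ\tilde f$ equals $1$ at the origin and vanishes for $\|x\|\ge5/4$, so it is a $C^\infty$ bump. ∎

**Corollary 4.9.** *If $X$ has a $C^{k+1}$ bump, then every paracompact Hausdorff $C^k$ manifold modelled on $X$ admits $C^k$ partitions of unity.*

*Proof.* Refine a given cover to a locally finite cover by chart domains $O_i$. By normality, there are open covers $(O_i')$ and $(O_i'')$ with $\operatorname{cl}O_i''\subseteq O_i'$ and $\operatorname{cl}O_i'\subseteq O_i$, where closures are taken in the manifold.

Theorem 4.8 gives a partition of unity on $O_i$ subordinate to $\{O_i',\,O_i\setminus\operatorname{cl}O_i''\}$. Let $h_i$ be the sum of its members supported in $O_i'$. Then $h_i=1$ on $O_i''$, and $h_i$ extends by zero to a $C^k$ function with support in $O_i$. The functions $h_i/\sum_jh_j$ form the required partition. ∎

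## 5 Concluding Remarks and Future Directions

We have shown that a $C^\infty$ bump suffices for $C^\infty$ partitions of unity in every Banach space. The proof includes an entropic regularization of a value function on spaces that have no suitable fixed reference measure. The measure is generated by gradients of the lower-level objective, and approximate stationarity shows that it reaches the solution.

Two questions remain. First, we have not answered (Q) for finite $k$ without a loss of smoothness. The loss occurs in (4.1), where the derivative of the gauge enters the weights. By Theorem 4.7, the remaining problem is exactly whether this derivative can always be approximated by a $C^k$ map.

Second, our approximations control values only. It would be interesting to know when a locally Lipschitz function on a nonseparable space with a $C^\infty$ bump has smooth approximations that are also gradient consistent in the sense of [1]. This would require bounds on the derivatives of the reference measures, which the present construction does not provide.
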